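\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[textwidth=16cm,textheight=23cm,centering]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{construction}{Construction}
\newtheorem{assumption}{Assumption}
\newtheorem{problem}{Problem}
\numberwithin{equation}{section}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}

\title{\bf A complete intersection theorem for cross $t$-intersecting families with applications to Hilton--Milner type theorems}
\author{Claude}
\date{Autonomous unpublished manuscript}

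\begin{document}
\maketitle

\begin{abstract}
We determine the maximum of $|\cF||\cG|$ over cross $t$-intersecting families $\cF,\cG\subseteq\binom{[n]}{k}$ for all $n$, $k$ and $t$. It is the square of the Ahlswede--Khachatrian bound. Outside degenerate cases it is attained only when $\cF=\cG$ is a largest Frankl family. This proves Hirschorn's conjecture for equal uniformities, and a conjecture of Lee, Siggers and Tokushige on biased measures.

Wen and Lv (2026) proved two Hilton--Milner type theorems for cross $t$-intersecting families and large $n$, one for $|\cF||\cG|$ and one for $\min\{|\cF|,|\cG|\}$. Wu and Zhang (2026) extended the product theorem to $n\geq(t+1)(k-t+1)$. We settle all smaller values of $n$, so that both problems are now solved, with all extremal pairs, for every $n>2k-t$.

The proof maximizes $xy/(1-x-y)$, where $x$ and $y$ are the densities of the two families. For this quantity we show that threshold families are optimal even when the uniformities differ.

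\medskip
\noindent\textbf{Keywords:} Cross $t$-intersecting families; Complete intersection theorem; Hilton--Milner theorem; Pushing--pulling
\end{abstract}

\section{Introduction}

Intersection problems ask how large a family of sets can be when its members are required to overlap. Write $[n]=\{1,\ldots,n\}$ and $[i,j]=\{i,\ldots,j\}$, and let $\binom{[n]}{k}$ be the family of $k$-subsets of $[n]$. A family $\cF\subseteq\binom{[n]}{k}$ is \emph{$t$-intersecting} if $|F\cap F'|\geq t$ for all $F,F'\in\cF$. A non-empty family is \emph{non-trivial} if the intersection $\cap\cF$ of its members has fewer than $t$ points. Any two $k$-subsets of $[n]$ share $t$ points when $n\leq2k-t$, so only $n>2k-t$ is of interest.

The Erd\H{o}s--Ko--Rado theorem \cite{EKR}, in the exact form due to Frankl \cite{Frankl76} and Wilson \cite{Wilson}, bounds the size of a $t$-intersecting family by $\binom{n-t}{k-t}$ when $n\geq(t+1)(k-t+1)$. For smaller $n$ the answer involves the following \emph{Frankl families}.

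\begin{construction}
For $0\leq r\leq k-t$ and $Z\in\binom{[n]}{t+2r}$, define
$$\cA_r(Z)=\left\{F\in\binom{[n]}{k}:|F\cap Z|\geq t+r\right\}.$$
Put $\cA_r=\cA_r([t+2r])$ and $M(n,k,t)=\max\{|\cA_0|,|\cA_1|,\ldots,|\cA_{k-t}|\}$.
\end{construction}

Frankl \cite{Frankl76} conjectured, and Ahlswede and Khachatrian proved, the \emph{complete intersection theorem}.

\begin{theorem}[\cite{AK97}]\label{thmAK}
Let $k\geq t\geq1$ and $n>2k-t$. If $\cF\subseteq\binom{[n]}{k}$ is $t$-intersecting, then $|\cF|\leq M(n,k,t)$.
\end{theorem}

They also determined the largest non-trivial $t$-intersecting families for all $n$ \cite{AK96}, completing the work of Hilton and Milner \cite{HM} and Frankl \cite{Frankl78}.

Two families $\cF\subseteq\binom{[n]}{k}$ and $\cG\subseteq\binom{[n]}{\ell}$ are \emph{cross $t$-intersecting} if $|F\cap G|\geq t$ whenever $F\in\cF$ and $G\in\cG$. This paper concerns the versions of the two theorems of Ahlswede and Khachatrian for such pairs.

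\subsection{The complete intersection theorem for two families}

Let $k=\ell$. Pyber \cite{Pyber} proved that $|\cF||\cG|\leq\binom{n-t}{k-t}^2$ for $t=1$ and $n\geq2k$. Frankl, Lee, Siggers and Tokushige \cite{FLST} proved the same bound for $t\geq14$ and $n\geq(t+1)k$. The exact range $n\geq(t+1)(k-t+1)$ was reached by Zhang and Wu \cite{ZW} for $t\geq3$, and by Tanaka and Tokushige \cite{TT} for $t=2$. These results cover the parameters for which $\cA_0$ is a largest Frankl family and, after taking complements, those for which $\cA_{k-t}$ is.

Much less has been known in between. Lee, Siggers and Tokushige \cite{LST1} conjectured a cross $t$-intersecting form of Theorem \ref{thmAK} for biased measures. They proved it for $r=1$ and $t\geq200$, and later for each fixed $r$ and sufficiently large $t$ \cite{LST2}. Our main result covers all parameters.

\begin{theorem}\label{thmmain}
Let $k\geq t\geq1$, $n>2k-t$ and $(n,t)\neq(2k,1)$. If $\cF,\cG\subseteq\binom{[n]}{k}$ are cross $t$-intersecting, then
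$$|\cF||\cG|\leq M(n,k,t)^2.$$
Equality holds if and only if $\cF=\cG=\cA_r(Z)$ for some $r$ with $|\cA_r|=M(n,k,t)$ and some $Z\in\binom{[n]}{t+2r}$.
\end{theorem}

The bound also holds for $(n,t)=(2k,1)$, because then $|\cF|+|\cG|\leq\binom{2k}{k}$, but there are many more extremal pairs. We do not use Theorem \ref{thmAK}, so the case $\cF=\cG$ gives another proof of it. The conjecture of Lee, Siggers and Tokushige is deduced in Section \ref{secrmk}.

Theorem \ref{thmmain} follows from a stronger inequality. The \emph{density} of $\cF\subseteq\binom{[n]}{k}$ is $\rho(\cF)=|\cF|/\binom{n}{k}$.

\begin{construction}
For $m\in[n]$ and an integer $a$, define
$$\cT_k(m,a)=\left\{F\in\binom{[n]}{k}:|F\cap[m]|\geq a\right\}.$$
If $a+b=m+t$, then $\cT_k(m,a)$ and $\cT_\ell(m,b)$ are cross $t$-intersecting, and we call them a \emph{threshold pair}.
\end{construction}

Hirschorn \cite[Conjecture 4]{Hirschorn} conjectured that $|\cF||\cG|$ is always maximized by a threshold pair. Bulgakov, Kozachinskiy and Vyalyi \cite{BKV} proved this up to a polynomial factor, and showed that the exact statement can fail. By Theorem \ref{thmmain}, it can fail only when $k\neq\ell$. The next theorem shows that it becomes true for all $k$ and $\ell$ once the product is suitably normalized.

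\begin{theorem}\label{thmodds}
Let $k,\ell\geq t\geq1$, $n>k+\ell-t$ and $(n,t)\neq(k+\ell,1)$. Over all non-empty cross $t$-intersecting families $\cF\subseteq\binom{[n]}{k}$ and $\cG\subseteq\binom{[n]}{\ell}$, the maximum of
\begin{equation}\label{equphi}
\frac{\rho(\cF)\rho(\cG)}{1-\rho(\cF)-\rho(\cG)}
\end{equation}
is attained by a threshold pair. If $k=\ell$, then it is attained by $\cF=\cG=\cA_r$, where $|\cA_r|=M(n,k,t)$.
\end{theorem}

The denominator in \eqref{equphi} is positive by Lemma \ref{lemsum}.

\subsection{Hilton--Milner type theorems for all $n$}

We use the notation of Wen and Lv \cite{WL} for the following families.

\begin{construction}
For $X\in\binom{[n]}{t}$ and $K,L\in\binom{[n]}{k+1}$ with $X\subseteq K\cap L$, define
$$\cH(X,K,L)=\left\{F\in\binom{[n]}{k}:X\subseteq F,\ F\cap(L\setminus X)\neq\emptyset\right\}\cup\{K\setminus\{x\}:x\in X\}.$$
Put $\cH=\cH([t],[k+1],[k+1])$, so that $|\cH|=\binom{n-t}{k-t}-\binom{n-k-1}{k-t}+t$. If $|K\cap L|\geq t+2$, we call $(\cH(X,K,L),\cH(X,L,K))$ a \emph{Hilton--Milner pair}.
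\end{construction}

Let $k\geq t+2\geq4$. Frankl and Wang \cite{FW} proved that non-trivial cross $t$-intersecting families satisfy $|\cF||\cG|\leq\max\{|\cA_1|,|\cH|\}^2$ if $n\geq4(t+2)^2k^2$ and $k\geq5$. Wen and Lv \cite[Theorem 1.7]{WL} lowered the bound on $n$ to
$$n\geq t+\max\{15(t+2)^2(k-t),10k^2\}$$
and found the extremal pairs. They also extended results of M\"ors \cite{Mors} and F\"uredi \cite{Furedi} for $t=1$ by proving \cite[Theorem 1.5]{WL} that $\min\{|\cF|,|\cG|\}\leq\max\{|\cA_1|,|\cH|\}$ whenever $|\cap(\cF\cup\cG)|<t$ and
$$n\geq t+(k-t)\max\{30(t+2),2ek\}.$$
The strongest earlier result is due to Wu and Zhang.

\begin{theorem}[{\cite[Theorem 1.5]{WZ}}]\label{thmWZ}
Let $k\geq t+2\geq4$ and $n\geq(t+1)(k-t+1)$. If $\cF,\cG\subseteq\binom{[n]}{k}$ are non-trivial and cross $t$-intersecting, then $|\cF||\cG|\leq\max\{|\cA_1|,|\cH|\}^2$. Equality holds if and only if $|\cA_1|\geq|\cH|$ and $\cF=\cG=\cA_1(Z)$ for some $Z$, or $|\cH|\geq|\cA_1|$ and $(\cF,\cG)$ is a Hilton--Milner pair.
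\end{theorem}

We remove the remaining restriction on $n$ from both problems. Put
$$M^*(n,k,t)=\max\{|\cH|,|\cA_1|,|\cA_2|,\ldots,|\cA_{k-t}|\}.$$

\begin{theorem}\label{thmprod}
Let $k\geq t+2\geq4$ and $n>2k-t$. If $\cF,\cG\subseteq\binom{[n]}{k}$ are non-trivial and cross $t$-intersecting, then
$$|\cF||\cG|\leq M^*(n,k,t)^2.$$
Equality holds if and only if one of the following holds.
\begin{itemize}
\item[\rm(i)] $\cF=\cG=\cA_r(Z)$ for some $Z$ and some $r\geq1$ with $|\cA_r|=M^*(n,k,t)$.
\item[\rm(ii)] $|\cH|=M^*(n,k,t)$ and $(\cF,\cG)$ is a Hilton--Milner pair.
\end{itemize}
\end{theorem}

\begin{theorem}\label{thmmin}
Let $k\geq t+2\geq4$ and $n>2k-t$. If $\cF,\cG\subseteq\binom{[n]}{k}$ are cross $t$-intersecting and $|\cap(\cF\cup\cG)|<t$, then
$$\min\{|\cF|,|\cG|\}\leq M^*(n,k,t),$$
with equality if and only if {\rm(i)} or {\rm(ii)} of Theorem \ref{thmprod} holds.
\end{theorem}

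What is new in these two theorems is the range $n<(t+1)(k-t+1)$. For $n>(t+1)(k-t+1)$ we deduce them from Theorem \ref{thmWZ}. Nothing else in the paper depends on that theorem.

\subsection{Organization}

In Section \ref{secexchange} we modify an optimal shifted pair at the first position where it fails to be symmetric. This exchange is a two-family form of the pushing--pulling method of Ahlswede and Khachatrian \cite{AK99}. Its dual, at the last such position, is the exchange of their generating set method \cite{AK97}, which was applied to pairs in \cite{ZW,WZ}. The quantity \eqref{equphi} is an increasing function of $xy/((1-x)(1-y))$, where $x$ and $y$ are the two densities, and the latter is familiar from eigenvalue bounds (see \cite{Haemers}).

Section \ref{secaverage} contains the new step. We add the gains from the two exchanges and compare the result with an average over threshold pairs, which forces the two positions to coincide. This leads to Theorem \ref{thmodds}. Theorems \ref{thmmain}, \ref{thmprod} and \ref{thmmin} are proved in Section \ref{secproofs}. Section \ref{secrmk} gives two applications and some remarks.

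\section{Breaks and the exchange procedure}\label{secexchange}

In this section and the next, $n,k,\ell,t$ are as in Theorem \ref{thmodds}. A \emph{pair} always consists of cross $t$-intersecting families $\cF\subseteq\binom{[n]}{k}$ and $\cG\subseteq\binom{[n]}{\ell}$. Put
$$s=t-1\quad\text{and}\quad s'=n-k-\ell+t-1.$$
Then $s$ and $s'$ are non-negative and not both zero, and $1\leq k,\ell\leq n-1$.

\begin{lemma}\label{lemsum}
If both families of a pair $(\cF,\cG)$ are non-empty, then $\rho(\cF)+\rho(\cG)<1$.
\end{lemma}

\begin{proof}
Join a $k$-set to an $\ell$-set if they share at most $s$ points. This bipartite graph has an edge since $s'\geq0$, and it is regular on each side. For a uniformly random edge $(F,G)$, the events $F\in\cF$ and $G\in\cG$ are disjoint. Hence $\rho(\cF)+\rho(\cG)\leq1$.

Suppose equality holds. Then exactly one of the two events occurs for each edge, so two $k$-sets with a common neighbour are both in $\cF$ or both outside it. Let $F,F'$ be $k$-sets with $|F\cap F'|=k-1$. If $s=0$, then $[n]\setminus(F\cup F')$ has size $\ell+s'-1\geq\ell$. If $s\geq1$, then adding $s-1$ points of $F\cap F'$ to $[n]\setminus(F\cap F')$ gives a set of size $\ell+s'\geq\ell$. In either case, any $\ell$-subset of this set is a common neighbour of $F$ and $F'$. It follows that $\cF=\binom{[n]}{k}$, so $\rho(\cG)=0$, a contradiction.
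\end{proof}

Let $\lambda>0$ be the maximum of \eqref{equphi}. Every pair, even one with an empty family, satisfies $\rho(\cF)\rho(\cG)\leq\lambda(1-\rho(\cF)-\rho(\cG))$. Equivalently,
\begin{equation}\label{equlambda}
(\rho(\cF)+\lambda)(\rho(\cG)+\lambda)\leq\lambda(1+\lambda).
\end{equation}
A pair is \emph{optimal} if both families are non-empty and equality holds in \eqref{equlambda}. Both families of an optimal pair have density strictly between $0$ and $1$.

We write $F-j+i$ for $(F\setminus\{j\})\cup\{i\}$. For $i<j$, the \emph{shift} $\sigma_{ij}$ replaces each $F\in\cF$ with $F\cap\{i,j\}=\{j\}$ by $F-j+i$, unless that set is already in $\cF$. A family is \emph{shifted} if no shift changes it. It is standard (see \cite{FLST}) that shifting both families of a pair preserves their sizes and the cross $t$-intersection property, and that finitely many such steps make both families shifted. In particular, shifted optimal pairs exist.

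Call $c\in[n-1]$ a \emph{break} of $\cF$ if $\cF$ is not invariant under the transposition of $c$ and $c+1$. A family of density strictly between $0$ and $1$ has at least one break. Put
$$\delta_i(\cF)=\rho(\{F\in\cF:i\in F\})\quad\text{and}\quad d_c(\cF)=\delta_c(\cF)-\delta_{c+1}(\cF).$$
If $\cF$ is shifted, then $d_c(\cF)$ is the density of the family of those $F\in\cF$ for which $F\cap\{c,c+1\}=\{c\}$ and $F-c+(c+1)\notin\cF$. So $d_c(\cF)\geq0$, with strict inequality exactly when $c$ is a break.

\begin{lemma}\label{lemcov}
Let $\cF\subseteq\binom{[n]}{k}$ and $m\in[n-1]$. Let $\mathbf F$ be a uniformly random $k$-set and $S=|\mathbf F\cap[m]|$. Then
$$\E\big[(S-\E S)\mathbf 1_{\mathbf F\in\cF}\big]=\frac1n\sum_{c=1}^{n-1}\min\{c,m\}\,(n-\max\{c,m\})\,d_c(\cF).$$
\end{lemma}

\begin{proof}
Write $\delta_i=\delta_i(\cF)$. Since $\E S=mk/n$ and $\sum_i\delta_i=k\rho(\cF)$, the left-hand side equals
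$$\sum_{i\leq m}\delta_i-\frac mn\sum_{i\leq n}\delta_i=\frac1n\sum_{i\leq m<j}(\delta_i-\delta_j).$$
Now substitute $\delta_i-\delta_j=\sum_{i\leq c<j}d_c(\cF)$.
\end{proof}

We shall use the following \emph{duality}. Let $F^*=\{n+1-i:i\in[n]\setminus F\}$ and $\cF^*=\{F^*:F\in\cF\}$. Since $|F^*\cap G^*|=n-k-\ell+|F\cap G|$, the map $(\cF,\cG)\mapsto(\cF^*,\cG^*)$ is a bijection onto the pairs for the parameters $(n,n-k,n-\ell,s'+1)$. These parameters again satisfy the hypotheses of Theorem \ref{thmodds}, with $s$ and $s'$ interchanged. The map preserves densities, and hence $\lambda$ and optimality. It also preserves shiftedness, and $d_{n-c}(\cF^*)=d_c(\cF)$.

\begin{assumption}\label{assumption}
Let $(\cF,\cG)$ be a shifted optimal pair, with $x=\rho(\cF)$ and $y=\rho(\cG)$. Let $u$ be the smallest position that is a break of $\cF$ or of $\cG$. Thus both families are invariant under all permutations of $[u]$.

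Partition $\binom{[n]}{k}$ into \emph{blocks} according to the \emph{tail} $F\setminus[u+1]$. The \emph{level} of a block is the common value of $|F\cap[u+1]|$ on it. A block is \emph{split} if it has members both inside and outside $\cF$. For an integer $a$, let $\cF_a$ be the set of members of $\cF$ in split blocks of level $a$, and let $\cF_a^+$ be the set of the other members of those blocks. Put $\alpha_a=(a/u)\rho(\cF_a)$. Define $\cG_b$, $\cG_b^+$ and $\beta_b$ in the same way from $\cG$.
\end{assumption}

A split block has level $a\in[u]$. Under the permutations of $[u]$ it has two orbits: the $\binom ua$ members avoiding $u+1$, and the $\binom u{a-1}$ members containing $u+1$. As $\cF$ is shifted, it contains the first orbit and not the second. Therefore, for $a\in[u]$,
\begin{equation}\label{equsizes}
\rho(\cF_a)=\frac{u\alpha_a}{a},\qquad\rho(\cF_a^+)=\frac{u\alpha_a}{u+1-a}.
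\end{equation}
The points $u$ and $u+1$ occur equally often in every block. In $\cF_a$, the point $u$ lies in a proportion $a/u$ of the members and $u+1$ lies in none. Hence
\begin{equation}\label{equdu}
d_u(\cF)=\sum_a\alpha_a.
\end{equation}
The same formulas hold for $\cG$.

\begin{lemma}\label{lemexchange}
Under Assumption \ref{assumption}, let $a+b=u+t$. Then both $(\cF\cup\cF_a^+,\cG\setminus\cG_b)$ and $(\cF\setminus\cF_a,\cG\cup\cG_b^+)$ are cross $t$-intersecting.
\end{lemma}

\begin{proof}
By symmetry it suffices to treat the first. Suppose that $F\in\cF_a^+$ and $G\in\cG$ satisfy $|F\cap G|<t$. We show that $G\in\cG_b$. Let $T$ and $T'$ be the tails of $F$ and $G$, and let $g=|G\cap[u+1]|$. Then
\begin{equation}\label{equbad}
t>|F\cap G|\geq|T\cap T'|+\max\{0,a+g-u-1\}.
\end{equation}
Fix $H\in\binom{[u]}{a}$ and put $F_0=H\cup T\in\cF$. Some $g$-subset of $[u+1]$ meets $H$ in exactly $\max\{0,a+g-u-1\}$ points. By \eqref{equbad}, its union with $T'$ is not in $\cG$. So the block of $G$ is split, and $G\in\cG_g$.

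Choose $J\in\binom{[u]}{g}$ with $|H\cap J|=\max\{0,a+g-u\}$, and put $G_0=J\cup T'\in\cG$. Then
$$t\leq|F_0\cap G_0|=|T\cap T'|+\max\{0,a+g-u\}.$$
Comparison with \eqref{equbad} gives $a+g-u\geq1$ and $|F_0\cap G_0|=t$. If $z\in T\cap T'$, then $F_0-z+(u+1)$ lies in $\cF$ by shiftedness, and it meets $G_0$ in only $t-1$ points. Hence $T\cap T'=\emptyset$. Thus $a+g-u=t$, that is, $g=b$.
\end{proof}

\begin{lemma}\label{lemlocal}
Under Assumption \ref{assumption}, let $a+b=u+t$. The following hold.
\begin{itemize}
\item[\rm(i)] $\alpha_a>0$ if and only if $\beta_b>0$. In particular, $u$ is a break of both families.
\item[\rm(ii)] Suppose $\alpha_a>0$, and put $\xi=(x+\lambda)/\alpha_a$ and $\eta=(y+\lambda)/\beta_b$. Then $s<a,b\leq u$, and
\begin{equation}\label{equlocal}
a\xi-(a-s)\eta\leq u,\qquad s\max\{\xi,\eta\}\leq u.
\end{equation}
The first inequality is strict unless $(\cF\setminus\cF_a,\cG\cup\cG_b^+)$ attains equality in \eqref{equlambda}.
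\item[\rm(iii)] $u\,d_u(\cF)\geq s(x+\lambda)$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) If $\alpha_a>0=\beta_b$, then $(\cF\cup\cF_a^+,\cG)$ is a pair by Lemma \ref{lemexchange}, and it violates \eqref{equlambda}. The converse is symmetric. The last assertion follows from \eqref{equdu}.

(ii) Both $a$ and $b$ lie in $[u]$, so $a-s=u+1-b\geq1$ and $b-s=u+1-a\geq1$. By \eqref{equsizes}, the pair $(\cF\setminus\cF_a,\cG\cup\cG_b^+)$ has densities $x-u\alpha_a/a$ and $y+u\beta_b/(a-s)$. Apply \eqref{equlambda} to it, use $\lambda(1+\lambda)=(x+\lambda)(y+\lambda)$, and divide by $\alpha_a\beta_b$. This gives
$$\Big(\xi-\frac ua\Big)\Big(\eta+\frac u{a-s}\Big)\leq\xi\eta,$$
which rearranges to $a\xi-(a-s)\eta\leq u$, with the stated condition for equality. The other exchange gives $b\eta-(b-s)\xi\leq u$. If $\xi\geq\eta$, then $s\xi\leq a\xi-(a-s)\eta\leq u$. If $\eta\geq\xi$, then $s\eta\leq b\eta-(b-s)\xi\leq u$.

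(iii) Choose $a$ with $\alpha_a>0$. By \eqref{equdu} and (ii), $u\,d_u(\cF)\geq u\alpha_a\geq s(x+\lambda)$.
\end{proof}

\section{Optimal pairs via averaging}\label{secaverage}

Let $\mathbf F\in\binom{[n]}{k}$ and $\mathbf G\in\binom{[n]}{\ell}$ be independent and uniformly random. Given $m\in[n-1]$, write
$$S=|\mathbf F\cap[m]|,\qquad S'=|\mathbf G\cap[m]|,\qquad W=S+S'-m-s,$$
and put
\begin{equation}\label{equtheta}
\theta=-\E W=m+s-\frac{m(k+\ell)}{n}=\frac{s(n-m)+s'm}{n}.
\end{equation}
The next lemma is obtained by summing \eqref{equlambda} over the threshold pairs with a given $m$.

\begin{lemma}\label{lemaverage}
For every $m\in[n-1]$, we have $\E\max\{W,0\}\leq\lambda\theta$.
\end{lemma}

\begin{proof}
For $a\in[m+s]$, let $x_a=\Prob(S\geq a)$ and $y_a=\Prob(S'\geq m+t-a)$. These are the densities of a threshold pair, so $x_ay_a\leq\lambda(1-x_a-y_a)$. As $a$ runs over $[m+s]$, so does $m+t-a$. Hence
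$$\sum_a(1-x_a-y_a)=m+s-\E S-\E S'=\theta.$$
By independence, $\sum_ax_ay_a$ is the expected number of integers $a$ with $m+t-S'\leq a\leq S$. That number is $\max\{W,0\}$.
\end{proof}

\begin{lemma}\label{lemthreshold}
Every shifted optimal pair is a threshold pair.
\end{lemma}

\begin{proof}
We use the notation of Assumption \ref{assumption}. Let $v$ be the largest position that is a break of $\cF$ or of $\cG$. Lemma \ref{lemlocal}, applied to $(\cF,\cG)$ and to its dual, shows that $u$ and $v$ are breaks of both families, and that
$$u\,d_u(\cF)\geq s(x+\lambda),\qquad(n-v)\,d_v(\cF)\geq s'(x+\lambda).$$
Suppose that $u<v$, and take $m=u$. All terms in Lemma \ref{lemcov} are non-negative. Keeping those with $c=u$ and $c=v$, we get
$$\E\big[(S-\E S)\mathbf 1_{\mathbf F\in\cF}\big]\geq\frac{u(n-u)d_u(\cF)+u(n-v)d_v(\cF)}{n}\geq\theta(x+\lambda).$$
Now $W=(S-\E S)+(S'-\E S')-\theta$, and $S'$ is independent of $\mathbf F$. Together with Lemma \ref{lemaverage}, this yields
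$$\E\big[W\mathbf 1_{\mathbf F\in\cF}\big]\geq\theta(x+\lambda)-\theta x=\lambda\theta\geq\E\max\{W,0\}.$$
But $W\mathbf 1_{\mathbf F\in\cF}\leq\max\{W,0\}$ always holds, so these two random variables are equal. In other words, $W\geq0$ whenever $\mathbf F\in\cF$, and $W\leq0$ whenever $\mathbf F\notin\cF$.

Since $1\leq m,\ell\leq n-1$, the variable $S'$ takes at least two values, say $g<g'$. Then $|F\cap[m]|\geq m+s-g$ for all $F\in\cF$, while $|F\cap[m]|\leq m+s-g'$ for all $F\notin\cF$. So $\cF=\cT_k(m,m+s-g)$. The only break of this family is $m=u$, which contradicts $u<v$.

Hence $u=v=:m$. Both families are shifted and invariant under the permutations of $[m]$ and of $[m+1,n]$. Therefore $\cF=\cT_k(m,a)$ and $\cG=\cT_\ell(m,b)$ for some $a$ and $b$. Every split block of $\cF$ has level $a$, and every split block of $\cG$ has level $b$. Lemma \ref{lemlocal}(i) now gives $a+b=m+t$.
\end{proof}

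When the uniformities agree, the two thresholds can be taken equal.

\begin{lemma}\label{lembalance}
If $k=\ell$, then $(\cA_r,\cA_r)$ is optimal for some $r\in[0,k-t]$.
\end{lemma}

\begin{proof}
By Lemma \ref{lemthreshold} and symmetry, there is an optimal threshold pair $\cF=\cT_k(m,a)$, $\cG=\cT_k(m,b)$ with $a\leq b$. Choose one with $b-a$ as small as possible. The only break of either family is $m$, and the split blocks of $\cF$ and $\cG$ are the blocks of levels $a$ and $b$, respectively. Thus
$$\alpha:=\alpha_a=d_m(\cF)>0\quad\text{and}\quad\beta:=\beta_b=d_m(\cG)>0.$$
If $a=b$, then $m=t+2r$ and $\cF=\cG=\cA_r$ with $r=a-t$. Here $r\geq0$ by Lemma \ref{lemlocal}(ii), and $r\leq k-t$ since $\cF\neq\emptyset$. So suppose that $a<b$.

Write $m'=n-m$, and $i'=m'-k+i$ for a level $i$. The dual pair is $(\cT_{n-k}(m',a'),\cT_{n-k}(m',b'))$, where $a'<b'$ and $a'+b'=m'+s'+1$. Lemma \ref{lemlocal}(ii) applies to both pairs with the same values $\xi=(x+\lambda)/\alpha$ and $\eta=(y+\lambda)/\beta$. It gives $a>s$, $a'>s'$ and
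\begin{equation}\label{equfour}
a\xi-(a-s)\eta<m,\qquad a'\xi-(a'-s')\eta\leq m',\qquad s\xi\leq m,\qquad s'\xi\leq m'.
\end{equation}
To see that the first inequality is strict, observe that
$$(\cF\setminus\cF_a,\cG\cup\cG_b^+)=(\cT_k(m+1,a+1),\cT_k(m+1,b)).$$
Both of these families contain $\cG$, so they are non-empty. By the minimality of $b-a$, this pair cannot attain equality in \eqref{equlambda}.

Put
$$\kappa=\frac sm+\frac{s'}{m'}>0\quad\text{and}\quad\gamma=\frac{a-s}{m}+\frac{a'-s'}{m'}>0.$$
Dividing the inequalities in \eqref{equfour} by $m$ or $m'$ and adding them in pairs, we obtain
\begin{equation}\label{equgoal}
\gamma(\xi-\eta)<2-\kappa\xi\quad\text{and}\quad2-\kappa\xi\geq0.
\end{equation}
We derive a contradiction from two further estimates.

First, counting the sets that define $d_m(\cF)$ and $d_m(\cG)$ gives
$$\alpha\binom nk=\binom{m-1}{a-1}\binom{m'-1}{a'-1},\qquad\beta\binom nk=\binom{m-1}{b-1}\binom{m'-1}{b'-1}.$$
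Since $a+b=m+s+1$ and $b\geq a+1$,
$$\binom{m-1}{a-1}\bigg/\binom{m-1}{b-1}=\prod_{i=1}^{s}\frac{b-i}{a-i}\geq\frac{a}{a-s}.$$
In the same way, the ratio of the other two binomial coefficients is at least $a'/(a'-s')$. Hence
\begin{equation}\label{equratio}
\frac\alpha\beta-1\geq\max\left\{\frac{s}{a-s},\frac{s'}{a'-s'}\right\}\geq\frac\kappa\gamma.
\end{equation}

Second, let $\tau=(m+s)/2$. By \eqref{equtheta}, $\tau-\E S=\theta/2=\kappa mm'/(2n)$. Lemma \ref{lemcov} therefore gives
$$\E\big[(S-\tau)\mathbf 1_{S\geq a}\big]=\frac{mm'}{2n}(2\alpha-\kappa x),\qquad\E\big[(S-\tau)\mathbf 1_{S\geq b}\big]=\frac{mm'}{2n}(2\beta-\kappa y).$$
The first expectation minus the second is $\sum_{i=a}^{b-1}(i-\tau)\Prob(S=i)$, and the range of summation is symmetric about $\tau$. Let $i<j$ lie in this range with $i+j=2\tau$. Then $i+j\geq m$ and $i'+j'=m'+s'\geq m'$, so
$$\binom nk\Prob(S=i)=\binom mi\binom{m'}{i'}\geq\binom mj\binom{m'}{j'}=\binom nk\Prob(S=j).$$
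Thus the sum is at most $0$, that is, $2\alpha-\kappa x\leq2\beta-\kappa y$. Subtracting $\kappa\lambda$ from both sides, we get
\begin{equation}\label{equreflect}
\alpha(2-\kappa\xi)\leq\beta(2-\kappa\eta).
\end{equation}

By \eqref{equreflect}, \eqref{equratio} and $2-\kappa\xi\geq0$,
$$\kappa(\xi-\eta)=(2-\kappa\eta)-(2-\kappa\xi)\geq\Big(\frac\alpha\beta-1\Big)(2-\kappa\xi)\geq\frac\kappa\gamma(2-\kappa\xi).$$
This contradicts the first inequality in \eqref{equgoal}.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thmodds}]
Shifted optimal pairs exist, so the first assertion follows from Lemma \ref{lemthreshold}. Let $k=\ell$. Each $(\cA_r,\cA_r)$ is a pair of non-empty families, so $\rho(\cA_r)<1/2$ by Lemma \ref{lemsum}. The function $z^2/(1-2z)$ is strictly increasing on $(0,1/2)$. Hence the optimal pair given by Lemma \ref{lembalance} consists of a largest Frankl family taken twice, and every such pair is optimal.
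\end{proof}

\section{The product bound and Hilton--Milner type results}\label{secproofs}

From now on $k=\ell$, so $s=t-1$ and $s'=n-2k+t-1$. We recall the usual comparison of the Frankl families.

\begin{lemma}\label{lemcompare}
Let $n>2k-t$ and $0\leq r<k-t$. Then $|\cA_{r+1}|-|\cA_r|$ has the same sign as $s(k-t-r)-s'(r+1)$.
\end{lemma}

\begin{proof}
We have
$$|\cA_{r+1}\setminus\cA_r|=\binom{t+2r}{r+1}\binom{n-t-2r-2}{k-t-r-1},\qquad|\cA_r\setminus\cA_{r+1}|=\binom{t+2r}{r}\binom{n-t-2r-2}{k-t-r}.$$
The ratio of these two numbers is $\big(1+\frac{s}{r+1}\big)\big/\big(1+\frac{s'}{k-t-r}\big)$.
\end{proof}

The next lemma reverses a shift. For $s,s'\geq1$ it is proved in \cite[Section 2]{FLST}, following \cite{AK97}. We repeat the argument so as to include the boundary cases.

\begin{lemma}\label{lemunshift}
Let $n,k,t$ be as in Theorem \ref{thmmain}, and let $|\cA_r|=M(n,k,t)$. If $\cF$ and $\cG$ are cross $t$-intersecting and $\sigma_{ij}(\cF)=\sigma_{ij}(\cG)=\cA_r(Z)$, then $\cF=\cG=\cA_r(Z')$ for some $Z'$.
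\end{lemma}

\begin{proof}
The shift does not affect sets containing both or neither of $i$ and $j$. For a $(k-1)$-set $E$ avoiding $i$ and $j$, it preserves the number of members of the family among $E\cup\{i\}$ and $E\cup\{j\}$. If $|Z\cap\{i,j\}|\neq1$, this number is always $0$ or $2$, and so $\cF=\cG=\cA_r(Z)$.

Otherwise, put $Z_0=Z\setminus\{i,j\}$. The number equals $1$ exactly when $|E\cap Z_0|=t+r-1$. For each such $E$, let $f(E),g(E)\in\{i,j\}$ be determined by $E\cup\{f(E)\}\in\cF$ and $E\cup\{g(E)\}\in\cG$. Join two such sets $E,E'$ if $|E\cap E'|=t-1$. For adjacent sets, cross $t$-intersection forces $f(E)=g(E')$.

The map $E\mapsto(Z_0\setminus E,E\setminus Z_0)$ identifies this graph with the direct product of the Kneser graphs $K(2r+s,r)$ and $K(2(k-t-r)+s',k-t-r)$. By Lemma \ref{lemcompare}, $s=0$ forces $r=0$, and $s'=0$ forces $r=k-t$. So each factor is either connected and non-bipartite, or a single vertex with a loop. Consequently, any two vertices of the product are joined by walks of every sufficiently large length. It follows that $f$ and $g$ are the same constant $z$, and $\cF=\cG=\cA_r(Z_0\cup\{z\})$.
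\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thmmain}]
We may assume that both families are non-empty. Put $x=\rho(\cF)$, $y=\rho(\cG)$, $z=\sqrt{xy}$ and $z_0=M(n,k,t)/\binom nk$. By Lemma \ref{lemsum}, $2z\leq x+y<1$. Theorem \ref{thmodds} gives
$$\frac{z^2}{1-2z}\leq\frac{xy}{1-x-y}\leq\frac{z_0^2}{1-2z_0}.$$
Hence $z\leq z_0$, which is the required bound.

Suppose that $z=z_0$. Then $x=y=z_0$ and the pair is optimal. Shift both families until they are shifted. By Lemma \ref{lemthreshold}, the result is a threshold pair $(\cT_k(m,a),\cT_k(m,b))$. Its families have split blocks of levels $a$ and $b$, so $|F\cap[m]|$ takes both of these values. As the two families have the same size, $a=b$. So both equal $\cA_r$ with $r=a-t$, and $|\cA_r|=M(n,k,t)$. Undoing the shifts one at a time by Lemma \ref{lemunshift}, we get $\cF=\cG=\cA_r(Z)$ for some $Z$. Conversely, every such pair attains the bound.
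\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thmprod}]
The pairs in (i) and (ii) are cross $t$-intersecting, their families are non-trivial, and each family has size $M^*(n,k,t)$. It remains to prove the bound and to show that no other pair attains it. Note that
$$s(k-t)-s'=(t+1)(k-t+1)-n.$$

Let $n\leq(t+1)(k-t+1)$. Lemma \ref{lemcompare} gives $|\cA_1|\geq|\cA_0|$, and Theorem \ref{thmmain} applied to $(\cH,\cH)$ gives $|\cH|\leq M(n,k,t)$. So $M^*(n,k,t)=M(n,k,t)$. The assertion now follows from Theorem \ref{thmmain}, since $\cA_0(Z)$ is trivial.

Let $n>(t+1)(k-t+1)$. By Lemma \ref{lemcompare}, $|\cA_r|$ is strictly decreasing in $r$. So $M^*(n,k,t)=\max\{|\cA_1|,|\cH|\}$, and the assertion is Theorem \ref{thmWZ}.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thmmin}]
We may assume that both families are non-empty. If both are non-trivial, the result follows from Theorem \ref{thmprod} and $\min\{|\cF|,|\cG|\}^2\leq|\cF||\cG|$.

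Otherwise we argue as in \cite{WL}. By symmetry, suppose that $X\subseteq\cap\cF$ with $|X|=t$. Some $G\in\cG$ has $|G\cap X|=t-j$ with $j\geq1$. Every $F\in\cF$ contains at least $j$ of the $k-t+j$ points of $G\setminus X$, and hence meets a fixed $(k-t+1)$-subset of $G\setminus X$. Therefore
$$|\cF|\leq\binom{n-t}{k-t}-\binom{n-k-1}{k-t}<|\cH|\leq M^*(n,k,t).\qedhere$$
\end{proof}

\section{Concluding remarks}\label{secrmk}

\subsection{Applications of Theorem \ref{thmmain}}

For $0<p<1$ and $\cF\subseteq2^{[n]}$, let $\mu_p(\cF)=\sum_{F\in\cF}p^{|F|}(1-p)^{n-|F|}$. Let
$$w_r(p)=\sum_{i=t+r}^{t+2r}\binom{t+2r}{i}p^i(1-p)^{t+2r-i}.$$
For $n\geq t+2r$, this is the measure of $\{F\subseteq[n]:|F\cap[t+2r]|\geq t+r\}$. The following is \cite[Conjecture 1]{LST1}. It follows from Theorem \ref{thmmain} by a standard limiting argument.

\begin{corollary}\label{cormeasure}
Let $t\geq1$, $0<p<1/2$ and $r=\lfloor(t-1)p/(1-2p)\rfloor$. If $\cF,\cG\subseteq2^{[n]}$ are cross $t$-intersecting, then $\mu_p(\cF)\mu_p(\cG)\leq w_r(p)^2$.
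\end{corollary}

\begin{proof}
For large $N$, let $k=\lfloor pN\rfloor$ and $\cF_N=\{F\in\binom{[N]}{k}:F\cap[n]\in\cF\}$, and define $\cG_N$ likewise. These families are cross $t$-intersecting, and their densities tend to $\mu_p(\cF)$ and $\mu_p(\cG)$ as $N\to\infty$.

Suppose that $|\cA_j|=M(N,k,t)$. Lemma \ref{lemcompare} gives $(N-2k+s)j\leq sk$, so $j\leq sp/(1-2p)$, that is, $j\leq r$. Hence $M(N,k,t)/\binom Nk$ tends to $\max_{j\leq r}w_j(p)$. This maximum is $w_r(p)$, because
$$w_{j+1}(p)-w_j(p)=\binom{t+2j}{j}p^{t+j}(1-p)^{j+1}\,\frac{sp-(j+1)(1-2p)}{j+1}\geq0$$
for $j<r$. Now apply Theorem \ref{thmmain} and let $N\to\infty$.
\end{proof}

Two families of sequences in $[q]^n$ are cross $t$-intersecting if every member of one agrees with every member of the other in at least $t$ coordinates. The case $q\geq t+1$ of the next result is known (see \cite{WF}). We use the compression argument of Frankl and F\"uredi \cite{FF}.

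\begin{corollary}
Let $q\geq3$ and $r=\lfloor(t-1)/(q-2)\rfloor$. If $\cF,\cG\subseteq[q]^n$ are cross $t$-intersecting, then $|\cF||\cG|\leq(q^nw_r(1/q))^2$. The bound is sharp for $n\geq t+2r$.
\end{corollary}

\begin{proof}
Fix a coordinate and a symbol $c\neq1$. In both families, replace $c$ by $1$ in that coordinate whenever the new sequence is not already present. This preserves the sizes and the cross $t$-intersection property. After finitely many such steps, both families are closed under changing entries to $1$.

Let $f\in\cF$ and $g\in\cG$. Changing $f$ to $1$ wherever it agrees with $g$ gives a member of $\cF$, so $f_i=g_i=1$ for at least $t$ indices $i$. Thus the sets $\{i:f_i=1\}$ and $\{i:g_i=1\}$ form cross $t$-intersecting families in $2^{[n]}$. Their $\mu_{1/q}$-measures are at least $|\cF|/q^n$ and $|\cG|/q^n$, and Corollary \ref{cormeasure} gives the bound. For sharpness, let both families consist of the sequences with at least $t+r$ ones among the first $t+2r$ entries.
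\end{proof}

\subsection{Further problems}

When $k\neq\ell$, Theorem \ref{thmodds} does not determine the maximum of $|\cF||\cG|$, since the two densities of an optimal pair need not be equal. In view of \cite{BKV}, the following question remains.

\begin{problem}
For which $n,k,\ell,t$ with $k\neq\ell$ is $|\cF||\cG|$ maximized by a threshold pair?
\end{problem}

Our argument relies on shifting, which can reduce the $t$-diversity of a family. It therefore does not improve the stability theorems of Wen and Lv \cite{WL} that are stated in terms of $t$-diversity. It would be interesting to know whether the exchanges of Section \ref{secexchange} can be carried out under a diversity constraint.

\end{document}
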